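\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The number of Hamilton cycles in sparse random graphs]{An asymptotic formula for the number of Hamilton cycles in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the number of Hamilton cycles in $G(n,p)$ up to a factor $1+o(1)$, for every $p$ above the Hamiltonicity threshold and also at the hitting time. A.a.s.\ it is asymptotic to $e\sqrt{\pi/2n}$ times an explicit product over the vertices and edges of the graph. We deduce that Janson's log-normal limit laws for $G(n,p)$ and $G(n,M)$ extend down to the threshold, and that at the hitting time the limit law is Gumbel.
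\end{abstract}

\maketitle

\section{Introduction}

This paper gives an asymptotic formula for the number $h(G)$ of Hamilton cycles in a random graph $G$, together with its limiting distribution, down to the threshold for Hamiltonicity.

By the theorems of Koml\'os and Szemer\'edi~\cite{KS} and Korshunov~\cite{Kor}, $G(n,p)$ is a.a.s.\ Hamiltonian once $np-\ln n-\ln\ln n\to\infty$. Bollob\'as~\cite{Bol} and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that the random graph process a.a.s.\ becomes Hamiltonian as soon as its minimum degree is two.

The expectation of $h(G(n,p))$ is $\frac12(n-1)!p^n$. For $p=\Omega(n^{-1/2})$ bounded away from $1$, Janson~\cite{Jan} proved that $\ln h$ is asymptotically normal, with center $\ln\E h-(1-p)/p$ and variance $2(1-p)/p$. For sparser graphs, the best estimate known to us is due to Glebov and Krivelevich~\cite{GK}. Improving on Cooper and Frieze~\cite{CF}, they showed that a.a.s.\ $h=n!p^ne^{o(n)}$ everywhere above the threshold, and $h=(\ln n/e)^ne^{o(n)}$ at the hitting time. They asked for an extension of Janson's theorem to smaller $p$, and Frieze~\cite[Section 2.2]{Fri} asks for the $o(n)$ term at the hitting time to be determined as accurately as possible.

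We replace the error factor $e^{o(n)}$ by $1+o(1)$. Since $\ln h$ has unbounded fluctuations, the main term has to depend on the graph. Let $e_1,e_2$ be the first two elementary symmetric polynomials, and let $D=D(G)$ be the set of vertices of degree less than $\frac1{100}\ln n$. We look for numbers $\rho_{vu}$, one for each ordered pair of adjacent vertices, such that
\begin{equation}\label{BP}
\rho_{vu}=0\quad(v\in D),\qquad
\rho_{vu}=\frac{e_1(\rho_{xv}:x\in N(v)\setminus\{u\})}{e_2(\rho_{xv}:x\in N(v)\setminus\{u\})}>0\quad(v\notin D).
\end{equation}
If this system has exactly one solution, we define
\[
\beta(G)=\frac{\prod_{v}e_2(\rho_{uv}:u\in N(v))}{\prod_{uv\in E(G)}(1+\rho_{uv}\rho_{vu})}.
\]
When $D=\emptyset$, this is the Bethe approximation to the number of $2$-factors of $G$. Our main result is the following.

\begin{theorem}\label{main}
Let $G\sim G(n,p)$ with $p\ge \ln n/n$. Then a.a.s.\ $\beta(G)$ is defined and
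\begin{equation}\label{formula}
h(G)=(1+o(1))\,e\sqrt{\frac{\pi}{2n}}\;\beta(G).
\end{equation}
\end{theorem}

Both sides vanish if some vertex has degree less than two. The formula leads to answers to the two questions above.

\begin{theorem}\label{clt}
There is a deterministic function
\begin{equation}\label{mu}
\mu(n,p)=\ln\Big(\frac{(n-1)!}{2}p^n\Big)-\frac{1-p}{p}+O\Big(\frac1{np^2}\Big)
\end{equation}
such that the following holds whenever $np-\ln n-\ln\ln n\to\infty$.
\begin{itemize}
\item[(i)] If $\limsup p<1$, then $\big(\ln h(G(n,p))-\mu\big)\big/\sqrt{2(1-p)/p}\to N(0,1)$ in distribution.
\item[(ii)] If $M=p\binom n2$ is an integer and $M=o(n^{3/2})$, then $\big(\ln h(G(n,M))-\mu\big)\big/\sqrt{2/(np^2)}\to N(0,1)$ in distribution.
\end{itemize}
\end{theorem}

\begin{theorem}\label{hit}
Let $G^*$ be the first graph of minimum degree two in the random graph process. Then a.a.s.\ \eqref{formula} holds for $G^*$, and for every real $c$,
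\[
\Prob\left[h(G^*)\le\Big(\frac{\ln n+\ln\ln n-1+c}{e}\Big)^n\right]\to e^{-e^{-c}}.
\]
\end{theorem}

Let us compare this with what is known in other models. For $G(n,M)$, Janson~\cite{Jan} found a log-normal limit when $M$ has order $n^{3/2}$, and concentration for larger $M$. Theorem~\ref{clt}(ii) covers the remaining range. For a $k$-regular graph, taking $D=\emptyset$ and $\rho_{uv}^2=2/(k-2)$ gives $\beta=\big((k-1)(1-2/k)^{(k-2)/2}\big)^n$. The right side of \eqref{formula} is then the asymptotic expectation of $h$ in the random $k$-regular graph with $k\ge3$ fixed~\cite{FJMRW}. In that model short cycles contribute a further random factor~\cite{JanReg}; see~\cite{AH} for recent work on $2$-factors. For permanents of dense doubly stochastic matrices there is an asymptotic formula of McCullagh~\cite{McC}; see also~\cite{DW}.

\subsection{Definitions and notation}

All graphs lie in $K_n$, and $d=np\ge\ln n$. Asymptotic estimates are uniform in $p$, and $C$ denotes an absolute constant that may change from line to line. We write $A$ for the adjacency matrix of $G$, $\one$ for the all-ones vector, and $\Pi$ for the orthogonal projection onto $\one$. The average of the entries of a vector $r$ is $\bar r$. Norms are Euclidean norms and the corresponding operator norms. Let $D^+$ be the set of vertices of degree less than $\frac1{100}\ln n+4$.

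For $u\ne v$ put $w_{uv}=\frac2d(A_{uv}-p)$, and put $w_{vv}=0$. For a graph $\Gamma$ let $w(\Gamma)=\prod_{e\in\Gamma}w_e$. In $G(n,p)$,
\begin{equation}\label{wmom}
\E w_e=0,\qquad \E|w_e|\le 4/n,\qquad \E w_e^2\le 4/(nd).
\end{equation}
The number of subgraphs of $K_n$ with $k$ edges and $\nu$ vertices, none of them isolated, is at most
\begin{equation}\label{count}
(en/\nu)^\nu(e\nu^2/2k)^k\le (Cn)^k(\nu/n)^{k-\nu}.
\end{equation}
We use Chernoff's bounds and two standard inequalities (see~\cite{BLM}). The Efron--Stein inequality says that $\Var F\le p\,\E\sum_{e\notin G}(F(G+e)-F(G))^2$ for every function $F$ of $G\sim G(n,p)$. The bounded differences inequality says that $\E e^{Y-\E Y}\le\exp(\sum c_i^2/8)$ if $Y$ is a function of independent variables and changing the $i$th variable changes $Y$ by at most $c_i$.

\subsection{Outline of the proofs}

\begin{itemize}
\item In Lemmas~\ref{jac}--\ref{holo} we solve \eqref{BP} and show that the solution is bounded and stable.
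\item Lemma~\ref{integral} writes $h(G)$ as an integral of a signed sum over linear forests. This combines Janson's expansion in centered edge indicators~\cite{Jan} with an integral formula like Godsil's for matchings~\cite{God}.
\item Lemmas~\ref{lead} and~\ref{loop} extract the main term by means of the loop series of Chertkov and Chernyak~\cite{CC}. Macris and Vuffray~\cite{MV} controlled such series for codes by polymer expansions. In our setting absolute values are too large, and cancellation is needed.
\item Lemma~\ref{spectral}, the main technical step, obtains this cancellation from the spectral gap for terms with few branch vertices. It handles self-avoidance by the color-coding of Alon, Yuster and Zwick~\cite{AYZ}. Lemma~\ref{long} combines it with a first moment bound for terms with many branch vertices.
\item Lemma~\ref{short} deals with short cycles, and Theorem~\ref{main} follows.
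\item Lemma~\ref{var} approximates $\ln\beta(G)$ by a quadratic function of the degrees. This gives Theorems~\ref{clt} and~\ref{hit}.
\end{itemize}

\section{The proofs}

Fix a large constant $C_0$, and call $G$ \emph{tame} if
\[
\|A-d\Pi\|\le C_0\sqrt d,\quad \Delta(G)\le C_0d,\quad d^3|D^+|\le n^{1/4},\quad \deg v\ge10^{-4}d\ \text{ for all } v\notin D.
\]
Then $G(n,p)$ is tame with probability $1-O(n^{-10})$. For the first condition this is \cite[Theorem 5.2]{LR}, and for the second it is Chernoff's bound. If $d>100\ln n$, then with this probability all degrees exceed $d/2$, which gives the last two conditions. If $d\le100\ln n$, the fourth is automatic. For the third, Chernoff's bound shows that for any $d\ge\ln n$, any vertex $v$ and any set $Y$ of $n-o(n)$ vertices,
\begin{equation}\label{low}
\Prob\big[|N(v)\cap Y|<\tfrac1{100}\ln n+4\big]\le e^{-0.9d}.
\end{equation}
So $\Prob[|D^+|\ge k]\le\binom nkn^{-0.9k}=n^{-\omega(1)}$ for $k=\lceil n^{1/5}\rceil$. In a tame graph,
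\begin{equation}\label{wnorm}
\|w\|=O(d^{-1/2}),\qquad |w_{uv}|\le 2/d,\qquad \textstyle\sum_u|w_{uv}|=O(1).
\end{equation}

We rescale \eqref{BP} by setting $r_{uv}=\sqrt{d/2}\,\rho_{uv}$. For edge weights $a$, which equal $A$ unless stated otherwise, put
\[
m_{uv}=\tfrac2da_{uv}r_{uv},\quad s_v=\sum_um_{uv},\quad q_v=\sum_um_{uv}^2,\quad f_v=\tfrac12(s_v^2-q_v),\quad z_{uv}=1+m_{uv}r_{vu}.
\]
Let $R(s,q)=2s/(s^2-q)$. We write $r_{vu}=r_v+t_{vu}$ and call the vector $\br=(r,t)=((r_v),(t_{vu}))$ a \emph{state}. Given a vertex set $S$, define a map $\Phi_{a,S}$ on states by
\[
r_v\mapsto R(s_v,q_v),\qquad t_{vu}\mapsto R(s_v-m_{uv},q_v-m_{uv}^2)-R(s_v,q_v)\qquad(v\notin S),
\]
and $r_v,t_{vu}\mapsto0$ for $v\in S$. The equations in \eqref{BP} describe a fixed point of $\Phi_{A,D}$.

Fix a smooth positive function $\tilde R$ on $\mathbb R^2$, bounded together with its first two derivatives, such that $\tilde R(s,0)$ is non-increasing and $\tilde R=R$ for $10^{-4}\le s\le3C_0$, $|q|\le10^{-9}$. Let $\tilde\Phi$ be the map $\Phi$ with $\tilde R$ in place of $R$.

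We allow the following perturbations. Let $H$ be a graph of maximum degree at most $4$. Let $a$ be a complex symmetric matrix that agrees with $A$ outside $H$ and has $|a_e|\le d^{1/4}$ on $H$. The coordinates $t_{vu}$ are then indexed by the pairs adjacent in $G\cup H$. A state is \emph{moderate} if its entries are $O(1)$ and $\|\br-(\one,0)\|=O(\sqrt{n/d})$. We set $\Pi(r,t)=(\Pi r,0)$.

\begin{lemma}\label{jac}
Let $G$ be tame, let $a$ be as above, and let $|S|\le2n/d$. At a moderate state with $|s_v|=\Omega(1)$ for $v\notin S$, the derivative of $\Phi_{a,S}$ is $-\Pi+O(d^{-1/2})$ in norm. For real $a$, the same holds for $\tilde\Phi_{a,S}$ at every real moderate state.
\end{lemma}

\begin{proof}
We have $\|a-d\Pi\|=O(\sqrt d)$ and $\sum_u|a_{uv}|^2=O(d)$. Hence $\sum_u|m_{uv}|^2=O(1/d)$ and $\|s-2\cdot\one\|=O(\sqrt{n/d})$. Differentiate in a unit direction $(\dot r,\dot t)$. By Cauchy--Schwarz,
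\[
\|\dot m\|=O(d^{-1/2}),\qquad\|\dot q\|=O(1/d),\qquad\|\dot s-2\Pi\dot r\|=O(d^{-1/2}).
\]
The derivative of the new $t_{vu}$ is $O(|\dot m_{uv}|+|m_{uv}|(|\dot s_v|+|\dot q_v|))$, and these numbers form a vector of norm $O(d^{-1/2})$. The derivative of the new $r_v$ is $(-\frac12+\alpha_v)\dot s_v+O(|\dot q_v|)$. Here $\alpha_v=O(1)$ for all $v$, and $\alpha_v=O(|s_v-2|+1/d)$ for $v\notin S$, so $\|\alpha\|=O(\sqrt{n/d})$. The entries of $\Pi\dot r$ have modulus at most $n^{-1/2}$. Thus $(\alpha_v\dot s_v)_v$ has norm $O(d^{-1/2})$, as required.
\end{proof}

Since $I+\Pi$ does not decrease norms, any two real moderate states satisfy
\begin{equation}\label{stab}
\|\br-\br'\|\le2\|(\br-\tilde\Phi\br)-(\br'-\tilde\Phi\br')\|.
\end{equation}

\begin{lemma}\label{good}
With probability $1-O(n^{-10})$, the graph $G\sim G(n,p)$ is tame, every vertex has $o(d)$ neighbors in $D$, and \eqref{BP} has a unique solution. Its state is moderate and satisfies, uniformly,
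\[
s_v=2\deg(v)/d+o(1),\qquad t_{vu}=O(1/d).
\]
In particular, $r_v$, $s_v$ and $f_v$ are $\Theta(1)$ for $v\notin D$.
\end{lemma}

\begin{proof}
By Brouwer's theorem, $\tilde\Phi_{A,S}$ always has a fixed point. If $G$ is tame and $|S|\le2n/d$, then every fixed point is moderate. Indeed, $t_{vu}$ and $q_v$ are $O(1/d)$, so $\|s-2\bar r\one\|=O(\sqrt{n/d})$, and hence $\|r-\tilde R(2\bar r,0)\one\|=O(\sqrt{n/d})$. Averaging gives $\bar r-\tilde R(2\bar r,0)=O(d^{-1/2})$. As a function of $\bar r$, the left side has slope at least $1$ and vanishes at $1$. So $\bar r=1+O(d^{-1/2})$, and the claim follows.

Let $\br$ be a fixed point for $S=D$. To estimate $s_v$ we leave $v$ out. Let $D^v$ consist of $v$ and the vertices of degree less than $\frac1{100}\ln n$ in $G-v$, so that $D\subseteq D^v\subseteq D^+\cup\{v\}$. For $S=D^v$ the edges at $v$ play no part in the equations. We can therefore choose a fixed point $\br^v$ whose entries $r^v_u$ depend only on $G-v$.

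The set $Y=\{u:|r^v_u-1|>d^{-1/4}\}$ contains $D^v$, is independent of the edges at $v$, and has size at most $Cn/\sqrt d$ if $G$ is tame. Let $j=\lceil d/\sqrt{\ln d}\rceil$. The probability that $|Y|\le Cn/\sqrt d$ and $|N(v)\cap Y|\ge j$ is at most $(eC\sqrt d/j)^j=n^{-\omega(1)}$. So assume that $|N(v)\cap Y|<j$ for every $v$.

Then $v$ has $o(d)$ neighbors in $D$. Also $|D^v\setminus D|\le j$, since $D^v\setminus D\subseteq N(v)\cup\{v\}$. So $\tilde\Phi_{A,D}$ moves $\br^v$ by $O(\sqrt j)$, and \eqref{stab} gives $\|\br-\br^v\|=O(\sqrt j)$. Consequently
\[
\sum_{u\in N(v)}|r_u-1|=O\big(d^{3/4}+j+\sqrt{dj}\big)=o(d).
\]
This proves the estimate for $s_v$. It also shows that $\tilde R=R$ at all the arguments used, so $\br$ solves \eqref{BP}.

For uniqueness, note that $G-D$ has minimum degree $\Omega(d)$. It has no bipartite component: if the classes were $X,X'$ with $|X|\ge|X'|$, the spectral bound would give $p|X|=O(\sqrt d)$ and then $e(X,X')=O(\sqrt d|X|)$. The function $e_1/e_2$ of at least two positive variables is homogeneous of degree $-1$ and strictly decreasing in each variable. Suppose that $\rho\ne\rho'$ are solutions and that $|\ln(\rho_{vu}/\rho'_{vu})|$ attains its maximum over $G-D$ at $(v,u)$. Then the maximum is attained, with the opposite sign, at every directed edge $(x,v)$ of $G-D$ with $x\ne u$. In a connected graph of minimum degree at least $3$, non-backtracking walks join any two directed edges. So the signs alternate around an odd cycle, which is impossible.
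\end{proof}

Fix the implied constants and $o(\cdot)$ terms in Lemma~\ref{good}, and call a graph \emph{good} if it satisfies the conclusion. From now on $r,t,m,s,q,f,z$ refer to its solution. Put
\begin{equation}\label{B}
B=\sum_{v\notin D}\ln f_v-\sum_{e\in G}\ln z_e,\qquad\text{so that}\qquad \beta(G)=(d/2)^ne^B\prod_{v\in D}f_v.
\end{equation}
All but $o(n)$ vertices have $r_v=1+o(1)$, $\deg v=(1+o(1))d$ and $s_v,f_v=2+o(1)$. Hence $B=n\ln(2/e)+o(n)$. For distinct non-adjacent $u,v$ we set $r_{vu}=r_v$, $t_{vu}=m_{uv}=0$ and $z_{uv}=1$. Then \eqref{BP} gives
\begin{equation}\label{stat}
z_{uv}(s_v-m_{uv})=r_{vu}f_v\qquad(v\notin D,\ u\ne v).
\end{equation}

\begin{lemma}\label{holo}
Let $G$ be good. Let $H$ have $O(d)$ edges, maximum degree at most $4$, and no vertex in $D^+$. Then $\Phi_{a,D}$ has a fixed point $\br(a)$ with $\|\br(a)-\br\|\le d^{-1/5}$ that is holomorphic on the polydisc $|a_e|<d^{1/4}$, $e\in H$. For $a\in\{0,1\}^H$, it gives the unique solution of \eqref{BP} for the graph with adjacency matrix $a$.
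\end{lemma}

\begin{proof}
By Lemma~\ref{jac}, the map $\frac12(\mathrm{id}+\Phi_{a,D})$ is $\frac23$-Lipschitz on the complex ball of radius $d^{-1/5}$ about $\br$. At the center it changes $O(d)$ coordinates by $O(d^{-3/4})$ and $O(d^2)$ coordinates by $O(d^{-7/4})$, so it moves the center by $O(d^{-1/4})$. It is therefore a contraction of the ball, and its iterates converge uniformly in $a$. For $a\in\{0,1\}^H$ the set $D$ is unchanged, the values $r_{vu}$ with $v\notin D$ are positive, and the uniqueness proof above still applies.
\end{proof}

We now turn to Hamilton cycles. Let $\phi(0)=y^2/2$, $\phi(1)=y$, $\phi(2)=1$, and $\phi(i)=0$ for $i\ge3$. Define
\[
Z(y)=\sum_Fw(F)\prod_{v}\phi(\deg_Fv),
\]
where $F$ runs over the spanning subgraphs of $K_n$ whose components are paths or single vertices.

\begin{lemma}\label{integral}
Fix $0<\eps<1$. With probability $1-e^{-\Omega(n)}$, for every interval $I$ with $[2-\eps,2+\eps]\subseteq I\subseteq(0,\infty)$,
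\[
\Big|(2/d)^nh(G)-\int_IZ(y)e^{-ny^2/4}\frac{dy}y\Big|\le(2/e)^ne^{-\Omega(n)}.
\]
\end{lemma}

\begin{proof}
If $F$ has $k$ edges and $c(F)$ non-trivial paths, then it lies in $2^{c(F)-1}(n-k-1)!$ Hamilton cycles of $K_n$. For $k<n$ let $Y_k=\sum_{e(F)=k}2^{c(F)}w(F)$, and let $Y_n$ be the sum of $w(\gamma)$ over all Hamilton cycles $\gamma$ of $K_n$. Expanding $\frac2dA_e=w_e+\frac2n$ gives
\[
(2/d)^nh(G)=Y_n+\sum_{k<n}J_kY_k,\qquad J_k=\tfrac12\big(\tfrac2n\big)^{n-k}(n-k-1)!=\int_0^\infty\Big(\frac{y^2}2\Big)^{n-k}e^{-ny^2/4}\frac{dy}y.
\]
Also $Z(y)=\sum_{k<n}(y^2/2)^{n-k}Y_k$. By orthogonality and \eqref{wmom}, $\E Y_n^2\le(4/d)^n$ and $\E Y_k^2\le(8n/d)^k/k!$ for $k<n$. By Stirling's formula, $J_k\le2^{k+1}(2/e)^n$.

It follows that $\sum_k2^k\E|Y_k|=e^{O(n/d)}$, and that the terms with $k>\eps n/4$ contribute $e^{-\omega(n)}$ to this sum. For $k\le\eps n/4$, the range $|y-2|>\eps$ carries an $e^{-\Omega(n)}$ fraction of $J_k$. This is Chernoff's bound for the Gamma distribution, in the variable $ny^2/4$. Markov's inequality finishes the proof.
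\end{proof}

Let $G$ be good. Until Theorem~\ref{main} is proved, we write
\[
y=2\bar r+\sigma,\qquad|\sigma|\le\sigma_0,\qquad\tau=1+|\sigma|\sqrt n,
\]
where $\sigma_0>0$ is a small constant. All estimates are uniform in $\sigma$. We need signed versions of our quantities, defined for all pairs of distinct vertices:
\[
\hat m_{uv}=w_{uv}r_{uv},\quad \hat z_{uv}=1+\hat m_{uv}r_{vu},\quad \hat s_v=y+\sum_u\hat m_{uv},\quad \hat f_v=\tfrac12\Big(\hat s_v^2-\sum_u\hat m_{uv}^2\Big).
\]
Clearly $\hat m_{uv}=m_{uv}+O(1/n)$ and $\hat z_{uv}=z_{uv}+O(1/n)$.

\begin{lemma}\label{lead}
We have $\hat s_v=s_v+\sigma+O(1/n)$ and $\hat f_v=f_v+s_v\sigma+\sigma^2/2+O(1/n)$. In particular, $\hat f_v=\Theta(1)$ for $v\notin D$. Moreover,
\[
e^{-ny^2/4}\frac{\prod_{v\notin D}\hat f_v}{\prod_{e\in K_n}\hat z_e}=\exp\Big(B+1-\big(\tfrac12+o(1)\big)n\sigma^2+O(n|\sigma|^3)+o(1)\Big).
\]
\end{lemma}

\begin{proof}
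From $\hat m_{uv}=m_{uv}-\frac2nr_{uv}$ we get $\hat s_v=s_v+\sigma+\frac2n(r_v-\sum_ut_{uv})$. Hence $\hat f_v=f_v+s_v\sigma+\sigma^2/2+c_v/n+O(|\sigma|/n+n^{-2})$, where
\[
c_v=2s_v\Big(r_v-\sum_ut_{uv}\Big)+2\sum_um_{uv}r_{uv}-\frac2n\sum_ur_{uv}^2=O(1).
\]
For adjacent $u,v$, Taylor's formula gives $t_{uv}=r_u^2r_v/d+O(d^{-2})$. So for all but $o(n)$ vertices the three terms of $c_v$ are $o(1)$, $4+o(1)$ and $-2+o(1)$. Since $s_v/f_v=r_v$ for $v\notin D$,
\[
\sum_{v\notin D}\ln(\hat f_v/f_v)=n\bar r\sigma-\big(\tfrac14+o(1)\big)n\sigma^2+1+O(n|\sigma|^3)+o(1).
\]
The formula for $t_{uv}$ also gives $r_{uv}r_{vu}/z_{uv}=r_ur_v+O(A_{uv}/d^2)$. As $\hat z_{uv}/z_{uv}=1-\frac2nr_{uv}r_{vu}/z_{uv}$, we obtain
\[
\sum_{e\in K_n}\ln(\hat z_e/z_e)=-\frac2n\sum_{u<v}r_ur_v-\frac2{n^2}\sum_{u<v}r_u^2r_v^2+o(1)=-n\bar r^2+o(1).
\]
Finally, $ny^2/4=n\bar r^2+n\bar r\sigma+n\sigma^2/4$.
\end{proof}

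Next we describe the corrections to this term. Let $\Gamma\subseteq K_n$ be a graph, possibly empty, without isolated vertices. A \emph{leaf} of $\Gamma$ is a vertex of degree one outside $D$. A \emph{node} is a vertex of $\Gamma$ that lies in $D$ or has degree at least three. A \emph{diagram} is such a graph with its half-edges labeled by $0,\dots,4$ as follows:
\begin{itemize}
\item the half-edge at a leaf has label $4$;
\item at any other vertex there are no non-zero labels, or they are one $1$, or two $2$s, or two $3$s;
\item an edge has label $3$ at both ends or at neither.
\end{itemize}
The edges labeled $3$ form disjoint cycles. Let $f_v^*=\hat f_v$ for $v\notin D$, and $f_v^*=1$ for $v\in D$. The half of $vu$ at $v$, when labeled $i$, gets the factor $\kappa^i_{vu}$, where
\[
\kappa^0_{vu}=-r_{vu},\quad\kappa^1_{vu}=\frac{\hat z_{uv}(\hat s_v-\hat m_{uv})}{f_v^*},\quad\kappa^2_{vu}=\frac{\hat z_{uv}}{\sqrt{f_v^*}},\quad\kappa^3_{vu}=\sqrt{\frac{\hat z_{uv}}{f_v^*}},\quad\kappa^4_{vu}=\frac{\sqrt n}{\tau}(\kappa^0_{vu}+\kappa^1_{vu}),
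\]
except that $\kappa^4_{vu}=0$ for $v\in D$. If a diagram has $l$ leaves and $c$ cycles labeled $3$, its weight $\wt(\Gamma)$ is $(-1)^c(\tau/\sqrt n)^lw(\Gamma)$ times the product of its half-edge factors.

There are numbers $\kappa^i_v=O(1)$ such that
\begin{equation}\label{kappa}
\kappa^i_{vu}=\kappa^i_v+O(d^{-1/2}).
\end{equation}
This is clear for $i\le3$. For $i=4$ and $v\notin D$, it holds because \eqref{stat} and Lemma~\ref{lead} give
\[
\hat f_v(\kappa^0_{vu}+\kappa^1_{vu})=\sigma\big(1-r_v(s_v+\sigma/2)\big)+O(|\sigma|/d+1/n).
\]

\begin{lemma}\label{loop}
For $S\subseteq D$, let $\Xi_S$ be the total weight of the diagrams with $V(\Gamma)\cap D=S$. Then
\[
Z(y)=\frac{\prod_{v\notin D}\hat f_v}{\prod_{e\in K_n}\hat z_e}\sum_{S\subseteq D}\Xi_S\prod_{v\in D\setminus S}\hat f_v.
\]
\end{lemma}

\begin{proof}
By inclusion--exclusion, $Z(y)=\sum_T(-1)^{\mathrm{cyc}(T)}\sum_{F\supseteq T}w(F)\prod_v\phi(\deg_Fv)$. Here $T$ is a union of $\mathrm{cyc}(T)$ disjoint cycles and $F$ is arbitrary. Fix $T$, and multiply by $\prod_e\hat z_e$. For $uv\notin T$, record whether $uv\in F$ by two variables in $\{0,1\}$, namely $i$ at $v$ and $j$ at $u$. Checking four cases gives
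\[
\hat z_{uv}\,w_{uv}^i\,1_{i=j}=\hat m_{uv}^i\hat m_{vu}^j+w_{uv}(-r_{vu})^{1-i}(-r_{uv})^{1-j}.
\]
Expand the product of these identities. Let $\Gamma$ consist of $T$ and the edges for which the second term is chosen. The sum over the variables now factors over the vertices.

At a vertex $v$ of $T$ all variables vanish, and each edge $vu\in\Gamma\setminus T$ contributes $-r_{vu}$. At any other vertex $v$, write $(-r_{vu})^{1-i}=-r_{vu}\hat m_{uv}^i+\hat z_{uv}i$ for each $vu\in\Gamma$, and expand again. The term $\hat z_{uv}i$ can be chosen for no edge, for one edge $vu$, or for two edges. Apart from the factors $-r$ and $\hat z$, the sum at $v$ is then $\hat f_v$, $\hat s_v-\hat m_{uv}$ or $1$, respectively. These choices are the labelings by $0,1,2$. At a leaf we merge the two possible labels into the label $4$. For $v\in V(\Gamma)\cap D$, any labeling that uses $0$ contributes nothing, since $r_{vu}=0$. Dividing by $\prod_{v\notin D}\hat f_v$ gives the stated weights.
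\end{proof}

Let $L=\lceil5\ln n/\ln d\rceil$, and note that $C^L=n^{o(1)}$. A \emph{short cycle} is a cycle of length at most $L$ that avoids $D$. A diagram is \emph{reduced} if none of its components is a short cycle. For $X\subseteq U\subseteq[n]$, let $\Sigma(U,k,X)$ be the sum of $2^{|V(\Gamma)|}\wt(\Gamma)$ over the reduced diagrams inside $U$ with $k$ edges and node set $X$. The set $U$ and the powers of $2$ will later be used to separate off the short cycles.

\begin{lemma}\label{spectral}
If $G$ is good, then $|\Sigma(U,k,X)|\le(Cd^{-1/4})^ke^{\tau^2/20}$ for all $U$, $X$ and $k\ge1$.
\end{lemma}

\begin{proof}
We may assume $|X|\le2k$. Fix the number of half-edges of each label at each node, and the number $b\le2k$ of vertices that are not nodes. There are at most $C^k$ choices, and they determine $2^{|V(\Gamma)|}\le4^k$. So it suffices to bound the total weight for one choice.

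We set up a generating function. Let $Y=U\setminus(D\cup X)$. The variable $\zeta$ marks edges, and $\theta_v$ marks a vertex $v\in Y$. For $v\in X$, the variable $\xi_{v,i}$ marks a half-edge at $v$ with label $i\le2$, and $\psi_v$ marks a pair of labels $3$. Define the following matrices and vectors indexed by $[n]\times\{0,\dots,4\}$, with unspecified entries equal to zero:
\begin{itemize}
\item $W_{(u,i),(v,j)}=\zeta w_{uv}\kappa^i_{uv}\kappa^j_{vu}$ if $u\ne v$ and both or neither of $i,j$ equal $3$;
\item $\Theta_{(v,i),(v,j)}=\theta_v$ if $v\in Y$ and $ij\in\{00,01,10,22,33\}$;
\item $\xi$ has the entries $\xi_{v,i}$, and $\lambda_{(v,4)}=\theta_v\tau/\sqrt n$ for $v\in Y$;
\item $P=\sum_{\ell\ge1}W(\Theta W)^\ell$, with the diagonal $5\times5$ blocks of the term $W\Theta W$ deleted.
\end{itemize}
The deletion prevents a walk from leaving a node and returning along the same edge. For $u,v\in X$ put
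\[
Q_{uv}=\sum_{i,j\le2}W_{(u,i),(v,j)}\xi_{u,i}\xi_{v,j},\qquad K^0_{uv}=\frac{W_{(u,3),(v,3)}}{1+Q_{uv}},\qquad K_{uv}=K^0_{uv}+P_{(u,3),(v,3)}.
\]
Let $\psi=\operatorname{diag}(\psi_v)$, and let $\tr^*$ be the trace with the entries at $(v,3)$ counted negatively. Define $\Psi=e^{\Psi_1+\Psi_2+\Psi_3}\prod_{\{u,v\}\subseteq X}(1+Q_{uv})$, where
\begin{gather*}
\Psi_1=\tfrac12(\xi+\lambda)^TP(\xi+\lambda)+\xi^TW\lambda+\tfrac12\lambda^TW\lambda,\\
\Psi_2=\sum_{\ell>L}\frac{\tr^*(W\Theta)^\ell}{2\ell},\qquad\Psi_3=-\sum_{\ell\ge1}\frac{\tr(\psi K)^\ell}{2\ell}+\frac{\tr(\psi K^0)^2}4.
\end{gather*}

Discard the monomials divisible by some $\theta_v^2$ or $\psi_v^2$. Then each part of $\Psi$ lists certain pieces of a diagram, once each and with their weights.
\begin{itemize}
\item The product lists the sets of edges inside $X$ that are not labeled $3$.
\item $\Psi_1$ lists the other paths not labeled $3$ whose interior lies in $Y$ and whose ends are nodes or leaves. The two ends may be the same node.
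\item $\Psi_2$ lists the cycles in $Y$ of length greater than $L$.
\item $\Psi_3$ lists the cycles labeled $3$ that meet $X$. Its last term removes the closed walks that use one edge twice. The denominator of $K^0_{uv}$ cancels the factor $1+Q_{uv}$ when $uv$ is labeled $3$.
\end{itemize}
A reduced diagram splits uniquely into such pieces. Hence the total weight we want is obtained as follows. Take the coefficient of $\zeta^k$ and the prescribed monomial in $\xi,\psi$. In the resulting polynomial $g(\theta)$, add the coefficients of the square-free monomials of degree $b$.

For $b=0$ this sum is $g(0)$. For $b\ge1$, let $\chi:Y\to[b]$ be a uniformly random coloring, and let $\omega_1,\dots,\omega_b$ be independent and uniform on the unit circle. Then the sum equals
\[
\frac{b^b}{b!}\,\E\Big[\overline{\omega_1\cdots\omega_b}\;g\big((\omega_{\chi(v)})_{v\in Y}\big)\Big],
\]
because a monomial survives the average over $\omega$ exactly when it uses each color once. By Cauchy's estimate, the sum has modulus at most $e^{2k}d^{-k/4}\sup|\Psi|$. The supremum is over the polydisc on which $|\zeta|\le d^{1/4}$ and all other variables have modulus at most $1$.

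On this polydisc, \eqref{wnorm} and \eqref{kappa} give $\|W\|=O(d^{-1/4})$. Indeed, for fixed labels $W/\zeta$ is $w$ multiplied on both sides by bounded diagonal matrices, plus a matrix with absolute row and column sums $O(d^{-1/2})$. Also $\|\Theta\|\le2$ and $Q_{uv}=O(d^{1/4}|w_{uv}|)=O(d^{-3/4})$. So $\|P\|$, $\|K^0\|$ and $\|K\|$ are $O(d^{-1/4})$, and all the series converge. Since $\|\xi\|^2\le3|X|$ and $\|\lambda\|\le\tau$,
\[
\Psi_1=o(|X|+\tau^2),\qquad|\Psi_2|\le Cn(Cd^{-1/4})^L=o(1),\qquad\Psi_3=o(|X|).
\]
Finally, $|1+Q|\le\exp(\operatorname{Re}Q+|Q|^2/2)$, while $\sum Q_{uv}=\frac12\xi^TW\xi=o(|X|)$ and $\sum|Q_{uv}|^2=O(|X|d^{-1/2})$. Thus $|\Psi|\le e^{k+\tau^2/20}$, and the lemma follows.
\end{proof}

Let $\mathcal L_S(U)$ be the sum of $2^{|V(\Gamma)|}\wt(\Gamma)$ over the reduced diagrams inside $U$ with $V(\Gamma)\cap D=S$.

\begin{lemma}\label{long}
With probability $1-O(n^{-0.26})$, the graph $G$ is good and, uniformly in $U$ and $\sigma$,
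\[
|\mathcal L_\emptyset(U)-1|+\sum_{S\ne\emptyset}d^{3|S|}|\mathcal L_S(U)|=o(e^{\tau^2/20}).
\]
\end{lemma}

\begin{proof}
The left side is at most $\sum_{k\ge1}\sum_{j\le2k}\Sigma_{k,j}$, where $\Sigma_{k,j}=\sum_{|X|=j}d^{3|X\cap D|}|\Sigma(U,k,X)|$. Lemma~\ref{spectral} handles $j=0$, so let $j\ge1$. As $d^3|D|\le n$, we have $\sum_{|X|=j}d^{3|X\cap D|}\le(2n)^j/j!$. Hence
\begin{equation}\label{first}
\Sigma_{k,j}\le(Cd^{-1/4})^k(n/j)^je^{\tau^2/20}.
\end{equation}

For a second bound we take absolute values. In a diagram of non-zero weight, vertices of $D$ have degree at most two. Let $N(k,\nu,j,l)$ be the sum of $|w(\Gamma)|d^{3|V(\Gamma)\cap D|}$ over the graphs with this property that have $k$ edges, $\nu$ vertices, $j$ nodes and $l$ leaves. Set it to zero if $G$ is not tame.

Fix $\Gamma$ and a candidate $S$ for $V(\Gamma)\cap D$, of size $i\le n^{1/4}$. If $S\subseteq D$, then each $v\in S$ has fewer than $\frac1{100}\ln n$ neighbors outside $S\cup N_\Gamma(v)$. These events are independent of each other and of $w(\Gamma)$. By \eqref{wmom} and \eqref{low}, the expected contribution of $(\Gamma,S)$ is at most
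\[
(4/n)^k(d^3e^{-0.9d})^i\le(4/n)^k(\nu/n)^{0.8i}.
\]
Summing degrees gives $k-\nu\ge(j-2i-l)/2$. Since $i\le j$, the bound \eqref{count} yields
\[
\E N(k,\nu,j,l)\le C^k(\nu/n)^{0.3j-l/2}.
\]
By Markov's inequality, with probability $1-O(n^{-0.26})$ none of these variables exceeds its bound by more than a factor $2^kn^{0.26}$. For $j\ge1$ we have $n^{0.26}\le\nu(n/\nu)^{0.26j}$ and $(\nu/j)^j\le e^\nu$. Also
\[
(\tau/\sqrt n)^l(\nu/n)^{-l/2}=(\tau^2/\nu)^{l/2}\le10^{\nu/2}e^{\tau^2/20}.
\]
The labelings and the half-edge factors cost at most $C^k$. Therefore
\begin{equation}\label{second}
\Sigma_{k,j}\le C^k(j/n)^{j/25}e^{\tau^2/20}.
\end{equation}
The geometric mean of \eqref{first} and \eqref{second}, with weights $1/26$ and $25/26$, is $(Cd^{-1/104})^ke^{\tau^2/20}$. Summing over $j$ and $k$ proves the lemma.
\end{proof}

For a short cycle $\gamma$, let $\wt(\gamma)$ be the total weight of its labelings. Let $\mathcal K(U)$ be the sum of $\prod_\gamma2^{|\gamma|}\wt(\gamma)$ over all families of disjoint short cycles inside $U$. We write $\E_U$ for the average over all $U\subseteq[n]$.

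\begin{lemma}\label{short}
With probability $1-O(d^{-2/3}+n^{-0.26})$, the graph $G$ is good and $\E_U|\mathcal K(U)-1|=o(e^\tau)$ uniformly in $\sigma$.
\end{lemma}

\begin{proof}
For a large constant $C_1$, put $\eta_v=\sum_{\gamma\ni v}C_1^{|\gamma|}|w(\gamma)|$, summing over all cycles of $K_n$ of length at most $L$. By \eqref{wmom}, $\E\sum_v\eta_v=n^{o(1)}$. In $\E\sum_v\eta_v^2$, pairs of equal cycles contribute at most $\sum_{\ell\ge3}(C/d)^\ell$. The union of two distinct intersecting cycles has more edges than vertices, and a graph with $k$ edges is the union of at most $3^k$ pairs. By \eqref{count}, such pairs contribute $n^{-1+o(1)}$. So with the required probability,
\begin{equation}\label{eta}
\sum_v\eta_v\le n^{0.3},\qquad\sum_v\eta_v^2\le d^{-1/12}.
\end{equation}

We next bound $\sum_\gamma\wt(\gamma)$. The square roots in $\wt(\gamma)$ pair up. So $\wt(\gamma)$ is $w(\gamma)$ times a polynomial in the quantities $r,\hat m,\hat z,\hat s,1/\hat f$ along $\gamma$. Let $g_\gamma$ be this polynomial with the hats removed. It does not depend on $\sigma$, and by Lemma~\ref{lead} and \eqref{eta},
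\begin{equation}\label{unhat}
\sum_\gamma|\wt(\gamma)-w(\gamma)g_\gamma|=O(\tau n^{-0.2}).
\end{equation}
There is a constant $C_2$ such that $|g_\gamma|\le C_2^{|\gamma|}$ at all the states $\br(a)$ of Lemma~\ref{holo}. We define $g_\gamma$ for every graph by the same formula, but set it to zero if $\gamma$ meets $D$, if \eqref{BP} is not uniquely solvable, or if this bound fails.

Take cycles $\gamma,\gamma'$ of length $\ell\le L$, and let $H=\gamma\cup\gamma'$ have $k$ edges. To estimate $\E[w(\gamma)w(\gamma')g_\gamma g_{\gamma'}]$, sample $G$ and then resample the pairs in $H$. By \eqref{low}, Lemma~\ref{holo} applies to $G$ and $H$ with probability $1-O(n^{-0.8})$. The exceptional event contributes at most $C^\ell n^{-k-0.8}$.

Outside that event, use the identity $\E[w_e\varphi(A_e)]=\frac{2(1-p)}n(\varphi(1)-\varphi(0))$ for each of the $k_1$ edges lying in just one of the cycles. This produces a mixed difference of $g_\gamma g_{\gamma'}$ of order $k_1$. By Lemma~\ref{holo} and Cauchy's estimate, its modulus is at most $C^\ell(d^{1/4}-1)^{-k_1}$. Each common edge contributes at most $4/(nd)$. Altogether,
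\[
\big|\E[w(\gamma)w(\gamma')g_\gamma g_{\gamma'}]\big|\le C^\ell n^{-k}(d^{-k/4}+n^{-0.8}).
\]
Here $\ell\le k\le2\ell$, and $H$ has at most $k$ vertices. By \eqref{count}, the second moment of $\sum_{|\gamma|=\ell}w(\gamma)g_\gamma$ is at most $C^\ell(d^{-\ell/4}+n^{-0.8})$. Minkowski's inequality over $3\le\ell\le L$ gives $\E(\sum_\gamma w(\gamma)g_\gamma)^2=O(d^{-3/4})$. So this square is at most $d^{-1/12}$ with probability $1-O(d^{-2/3})$. By \eqref{unhat}, we may now assume that $\sum_\gamma\wt(\gamma)=o(\tau)$.

To pass to families of cycles we use the standard induction for polymer models (cf.~\cite{Dob}). We claim that $|\mathcal K(U)/\mathcal K(U-v)-1|\le\eta_v$ for $v\in U$. Indeed,
\[
\frac{\mathcal K(U)}{\mathcal K(U-v)}=1+\sum_{v\in\gamma\subseteq U}2^{|\gamma|}\wt(\gamma)\frac{\mathcal K(U\setminus V(\gamma))}{\mathcal K(U-v)}.
\]
By induction on $|U|$, the last ratio is positive and at most $2^{|\gamma|}$, which proves the claim if $C_1$ is large. The claim also shows that this ratio is $1+O(2^{|\gamma|}\sum_{u\in\gamma}\eta_u)$. Taking logarithms and removing the vertices one at a time, we find
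\[
\ln\mathcal K(U)=\sum_{\gamma\subseteq U}2^{|\gamma|}\wt(\gamma)+O\Big(\sum_v\eta_v^2\Big).
\]
Thus $\alpha=\E_U\ln\mathcal K(U)$ is $o(\tau)$. Adding $v$ to $U$ changes $\ln\mathcal K(U)$ by at most $2\eta_v$. The bounded differences inequality and Jensen's inequality now give $\E_U(\mathcal K(U)-1)^2\le e^{2\alpha+o(1)}-2e^\alpha+1=o(e^{2\tau})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove that the theorem holds with failure probability
\begin{equation}\label{fail}
O(d^{-2/3}+n^{-0.26}).
\end{equation}
Assume the conclusions of Lemmas~\ref{long} and~\ref{short}, and of Lemma~\ref{integral} with $\eps=\sigma_0/2$. By \eqref{low}, the set $D$ spans an edge with probability at most $nde^{-1.8d}\le n^{-0.7}$, so assume that it spans none. We may also assume $\delta(G)\ge2$. Then $f_v\ge d^{-3}$ for $v\in D$, and hence $\sum_{v\in D}|\hat f_v/f_v-1|=O(d^3|D|\tau/\sqrt n)=o(\tau)$.

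Every diagram is the disjoint union of a reduced diagram and a family of short cycles. If it has $\nu$ vertices, a random $U$ contains the former and avoids the latter with probability $2^{-\nu}$. Therefore
\[
\Xi_S=\E_U\big[\mathcal L_S(U)\,\mathcal K([n]\setminus U)\big].
\]
Lemmas~\ref{long} and~\ref{short} now give
\[
\sum_{S\subseteq D}\Xi_S\prod_{v\in D\setminus S}\hat f_v=\big(1+o(e^{2\tau+\tau^2/20})\big)\prod_{v\in D}f_v.
\]
Note that $2\tau+\tau^2/20\le n\sigma^2/4+O(1)$. By Lemmas~\ref{lead} and~\ref{loop} and by \eqref{B},
\[
Z(y)e^{-ny^2/4}=e\,(2/d)^n\beta(G)\exp\Big(-\big(\tfrac12+o(1)\big)n\sigma^2+O(n|\sigma|^3)\Big)\big(1+o(e^{n\sigma^2/4})\big).
\]
Choose $\sigma_0$ so small that the cubic term is at most $n\sigma^2/10$. Integrate against $dy/y$ over $|\sigma|\le\sigma_0$, and recall that $\bar r=1+o(1)$. By dominated convergence in the variable $\sigma\sqrt n$, the integral is
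\[
(1+o(1))\,e\,(2/d)^n\beta(G)\cdot\tfrac12\sqrt{2\pi/n}.
\]
Since $(2/d)^n\beta(G)=(2/e)^ne^{o(n)}$, the error in Lemma~\ref{integral} is negligible.
\end{proof}

For the limit laws it remains to understand $B$. Put $x_v=\deg(v)/d-1$ and $\Lambda=\sum_v(x_v-x_v^2)$. Let $F=B-\Lambda$ if $G$ is good, and $F=0$ otherwise.

\begin{lemma}\label{var}
In $G(n,p)$ we have $\Var F=O(n/d^3)$ and $\E F=n\ln(2/e)+O(n/d^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal E=n/d^2+n\bar x^2+\sum_vx_v^4$. Then $\E\mathcal E=O(n/d^2)$ and $|D|=O(\mathcal E)$. Let $G$ be good. The spectral bound gives $s/2=\bar r\one+x+\alpha$, where $\|\alpha\|=O(\sqrt n/d)$ and $\alpha_v=O(1)$. For every $v$,
\[
r_v=2-s_v/2+O\big((s_v-2)^2+1/d\big)=2-s_v/2+O\big(x_v^2+|\alpha_v|+1/d\big).
\]
Hence $\|(I+\Pi)(r-\one+x)\|^2=O(\mathcal E)$, and so
\begin{equation}\label{lin}
\|r-\one+x\|^2=O(\mathcal E).
\end{equation}

Regard the expression for $B$ in \eqref{B} as a function $\mathcal B$ of the variables $r_{uv}$ on the directed edges of $G-D$. By \eqref{stat}, its gradient vanishes at the solution. If all $r'_{uv}=\Theta(1)$, Taylor's formula therefore gives
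\begin{equation}\label{taylor}
\mathcal B(r')=B+O\Big(\frac1d\sum_{(u,v)}(r'_{uv}-r_{uv})^2\Big).
\end{equation}

Suppose that $G'=G+uv$ is also good, with solution $\br'$. The map $\tilde\Phi$ of $G'$ moves $\br$ by $O(1/d)$ if $u,v\notin D$, and by $O(1)$ otherwise. By \eqref{stab}, the same bounds hold for $\|\br'-\br\|$. In the second case at most two vertices leave $D$. So $B(G')=\mathcal B(r')+O(1)$, and $F(G')-F(G)=O(1)$. In the first case the new edge multiplies each of $f'_u,f'_v$ by $z'_{uv}$, so
\[
B(G')=\mathcal B(r')+\ln z'_{uv}=B+\tfrac2dr_ur_v+O(d^{-2}).
\]
In this case we obtain
\[
F(G')-F(G)=\tfrac2d\big((r_u-1+x_u)+(r_v-1+x_v)+(r_u-1)(r_v-1)\big)+O(d^{-2}).
\]
By \eqref{lin}, the squares of all these differences sum to $O(n\mathcal E/d^2+n|D|)$. By \eqref{low}, this has expectation $O(n^2/d^4)$. The expected number of non-edges $e$ for which $G$ or $G+e$ is not good is $O(n^{-7})$, and always $F=O(n)$. The Efron--Stein inequality now gives the variance bound.

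For the mean, let $b_v=d/\deg v$ for $v\notin D$, and $b_v=0$ for $v\in D$. Then $b_v=1-x_v+O(x_v^2)$ for all $v$. Put $r'_{uv}=b_u$. By \eqref{lin} and \eqref{taylor}, $B=\mathcal B(r')+O(\mathcal E)$. For $v\notin D$ let
\[
\eps_v=b_v(Ab)_v/d-1=b_v(A(b-\one))_v/d.
\]
The spectral bound gives $\|Ax/d\|^2=O(\mathcal E)$, so $\|\eps\|^2=O(\mathcal E)$. We have $s'_v=2(1+\eps_v)/b_v$, and expanding the logarithms gives
\begin{align*}
\mathcal B(r')&=\sum_{v\notin D}\Big(\ln\frac{s_v'^2}2-\frac{q'_v}{s_v'^2}-(1+\eps_v)+\frac{q'_vb_v^2}4\Big)+O(n/d^2)\\
&=\sum_{v\notin D}\big(\ln(2/e)+2\ln(1+x_v)+\eps_v\big)+O(\mathcal E).
\end{align*}
Moreover,
\[
\sum_{v\notin D}\eps_v=\tfrac1d(b-\one)^TA(b-\one)-\sum_vx_v-|D|=\tfrac1dx^TAx-\sum_vx_v+O(\mathcal E).
\]
So for good graphs $F=n\ln(2/e)+\frac23\sum_vx_v^3+\frac1dx^TAx+O(\mathcal E)$. Now $\E x_v^3=O(d^{-2})$. Conditionally on $uv\in G$, the variables $x_u,x_v$ are independent with mean $O(1/d)$, so $\E\,x^TAx/d=O(n/d^2)$. Graphs that are not good contribute $O(n^{-6})$ to these expectations.
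\end{proof}

\begin{proof}[Proof of Theorem~\ref{clt}]
Define
\[
\mu(n,p)=1+\tfrac12\ln\frac\pi{2n}+n\ln\frac d2+\E F+\E\Lambda.
\]
Since $\E\Lambda=-1-(1-p)/p+O(1/d)$, Lemma~\ref{var} and Stirling's formula give \eqref{mu}. On the event used in the proof of Theorem~\ref{main}, $\sum_{v\in D}\ln f_v=O(|D|\ln d)=o(\sqrt n/d)$. By Chebyshev's inequality, $|F-\E F|\le\sqrt n\,d^{-7/6}$ with probability $1-O(d^{-2/3})$. Hence, for every $p\ge\ln n/n$ and outside an event of probability \eqref{fail},
\begin{equation}\label{red}
\delta(G)\le1\qquad\text{or}\qquad\ln h(G)=\mu+\Lambda-\E\Lambda+o(1+\sqrt n/d).
\end{equation}

For (i), the sum $\sum_vx_v=2e(G)/d-n$ is asymptotically normal with variance $(2+o(1))(1-p)/p$. By the Efron--Stein inequality, $\Var\sum_vx_v^2=O(n/d^2)=o(1/p)$. Since $\delta(G)\ge2$ a.a.s., (i) follows.

In (ii) we have $d=o(\sqrt n)$. So \eqref{fail} is $o(d^{-1/2})$, and the error in \eqref{red} is $o(\sqrt n/d)$. If $|M'-M|\le\sqrt n$, then $G(n,p)$ has exactly $M'$ edges with probability $\Omega((nd)^{-1/2})$. Thus the probabilities that \eqref{red} fails in $G(n,M')$, summed over these $M'$, total $o(\sqrt n)$. It follows that there are $M^-\le M\le M^+$ with $M^+-M^-=o(\sqrt n)$ such that \eqref{red} holds a.a.s.\ in both $G(n,M^\pm)$. Here $\mu$ and $\E\Lambda$ keep their values from $G(n,p)$.

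In $G(n,M^\pm)$ the minimum degree is a.a.s.\ at least two. The degrees are hypergeometric, and their first two moments show that the mean of $\Lambda$ is $\E\Lambda+o(\sqrt n/d)$. Also, $\Lambda$ is a constant minus $2/d^2$ times the number of paths with two edges. For $n\ll M^\pm\ll n^2$ this number is asymptotically normal with variance $(1+o(1))nd^2/2$; see~\cite[Chapter 6]{JLR}. So the limit in (ii) holds for $G(n,M^-)$ and $G(n,M^+)$, with the same normalization. Since $h$ is increasing, it holds for $G(n,M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hit}]
Give the pairs independent uniform arrival times in $[0,1]$. Let $G_p$ be the graph at time $p$, and let $p^*$ be the hitting time. Put $d_0=\ln n+\ln\ln n$. It is classical that $\Prob[np^*\le d_0+c]\to e^{-e^{-c}}$; see~\cite{KS}.

Fix $c>0$ and let $I=\{p:|np-d_0|\le c\}$. For $p\in I$, let $\mathcal F_p$ be the set of graphs of minimum degree at least two that violate either \eqref{formula}, with the error term proved above, or the inequality
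\begin{equation}\label{two}
|\ln h-n\ln(d/e)+n/d|\le nd^{-3/2}.
\end{equation}
By Theorem~\ref{main}, \eqref{mu}, \eqref{red} and $\Var\Lambda=O(n/d)$, we have $\Prob[G_p\in\mathcal F_p]=o(1)$ uniformly on $I$.

Let $N_p$ count the vertices of degree two in $G_p$. Since $\Prob[\mathrm{Bin}(n-2,p)\le2]=O(\ln n/n)$ on $I$, we have $\E N_p^2=O(\ln^2n)$. The last edge of $G^*$ meets a vertex of degree two. Summing over this edge and integrating over its arrival time,
\[
\Prob[p^*\in I,\ G^*\in\mathcal F_{p^*}]\le\int_I\E\big[2N_p\,1_{G_p\in\mathcal F_p}\big]\frac{dp}p=o(\ln n)\int_I\frac{dp}p=o(1),
\]
where we used Cauchy--Schwarz. As $c$ is arbitrary, $G^*$ a.a.s.\ satisfies \eqref{formula}, and also \eqref{two} with $d=np^*$. The latter gives $e\,h(G^*)^{1/n}=np^*-1+o(1)$, which completes the proof.
\end{proof}

\section{Concluding remarks}

We have determined $h(G)$ asymptotically from the moment it becomes positive. In particular, above the threshold and for $p=o(1/\ln n)$, the factor $e^{o(n)}$ in the theorem of Glebov and Krivelevich is $e^{-(1+o(1))/p}$. The formula is also easy to evaluate. By Lemma~\ref{jac}, the iterates of $\frac12(\mathrm{id}+\tilde\Phi_{A,D})$ started at $(\one,0)$ converge geometrically on good graphs. So $O(\ln n)$ iterations a.a.s.\ give $h(G)$ up to a factor $1+o(1)$.

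The centering $\mu(n,p)$ is defined by an expectation. The two explicit terms in \eqref{mu} can replace it in Theorem~\ref{clt}(i) when $p\gg n^{-2/3}$, but we have no closed form of the required accuracy for smaller $p$. It would also be interesting to know whether \eqref{formula}, corrected by a factor for short cycles, holds for all regular graphs with a sufficiently large spectral gap.

\end{document}
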